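\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{Assumptions}{Assumptions}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Fl}{\mathcal F\ell}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Vc}{\mathcal V}
\newcommand{\Wc}{\mathcal W}
\newcommand{\Zc}{\mathcal Z}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Pb}{\mathbf P}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\les}{\lesssim}
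\newcommand{\eps}{\varepsilon}
\newcommand{\HA}{\textup{($\mathbf H_{\mathrm A}$)}}
\newcommand{\HE}{\textup{($\mathbf H_{\mathrm E}$)}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Global exact controllability of NLS with one control]{Small-time global exact controllability of the nonlinear Schr\"odinger equation with a single bilinear control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $i\partial_t\psi=-\partial_x^2\psi+u(t)\mu(x)\psi+\kappa|\psi|^{2m}\psi$ on the torus, driven by one real control $u$. Let $\max\{\frac12-\frac1m,0\}<s<2$. We prove that, for a generic potential with $\hat\mu_k=O(|k|^{-s})$ and for every $\kappa\in\R$, any two states of $H^s(\T)$ with the same mass can be joined exactly in any prescribed time. The potential $\sum_{k\ge1}k^{-s}\cos(kx+k^4)$ is an explicit example. The earlier results, due to Buffe, Duca and Robert and to Nersesyan, use five controls, restrict $\kappa$, and apply to smaller classes of states. The proof rests on controls oscillating near a high eigenvalue, which turn the tail of the Fourier series of $\mu$ into finite-rank operators acting on the low modes.
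\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A quantum particle or a condensate on a ring is usually steered by a field whose shape is fixed by the apparatus, so that only its intensity can be varied. With a single field of this kind, the state obeys
\begin{equation}\label{NLS}\tag{NLS}
i\partial_t\psi=-\partial_x^2\psi+u(t)\mu(x)\psi+\kappa|\psi|^{2m}\psi,\qquad (t,x)\in(0,T)\times\T .
\end{equation}
Here $\T=\R/2\pi\Z$, $m\in\N^*$, $\kappa\in\R$, the potential $\mu$ is a real distribution, and $u\in L^2((0,T);\R)$ is the control. The mass $\|\psi\|_{L^2}^2$ is conserved. A smooth potential cannot give exact controllability \cite{BMS}, so $\mu$ must be rough.

Buffe, Duca and Robert \cite{BDR} recently proved that \eqref{NLS} is locally well-posed in $H^s(\T)$ when
\[
\mu\in\Fl^{s,\infty}(\T;\R),\quad\text{that is,}\quad \sup_{k\in\Z}\jb{k}^s|\hat\mu_k|<\infty,
\]
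and $s>s_c$. Here $s_c=\max\{\frac12-\frac1m,0\}$ if $\kappa\ne0$, and $s_c=0$ if $\kappa=0$, in which case we take $m=1$. (Their sign convention is recovered by conjugating $\psi$.) Combining two rough potentials with $1,\cos x,\sin x$, they obtained exact controllability in small time within a class of nowhere vanishing states. The present work has two aims.
\begin{itemize}[leftmargin=2em,rightmargin=2em]
\item To control \emph{all} the states of $H^s$, down to the threshold $s_c$, with no condition on $\kappa$.
\item To do so with \emph{one} control.
\end{itemize}

\subsection{Main results}

We say that \eqref{NLS} is \emph{small-time globally exactly controllable in $H^s$} if the following holds. For every $T>0$ and all $\psi_1,\psi_2\in H^s(\T;\C)$ with $\|\psi_1\|_{L^2}=\|\psi_2\|_{L^2}$, there is $u\in L^2((0,T);\R)$ such that the solution with $\psi(0)=\psi_1$ exists on $[0,T]$ and satisfies $\psi(T)=\psi_2$. Solutions are those of \cite{BDR}; see Section~\ref{SUB:WP}.

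\begin{theorem}\label{THM:generic}
Let $0<s<2$. There is a residual subset $\mathcal G_s$ of the Banach space $\Fl^{s,\infty}(\T;\R)$ with the following property. For every $\mu\in\mathcal G_s$, and all $m\in\N^*$ and $\kappa\in\R$ such that $s>s_c$, the equation \eqref{NLS} is small-time globally exactly controllable in $H^s$.
\end{theorem}

\begin{theorem}\label{THM:explicit}
Let $m\in\N^*$, $\kappa\in\R$ and $s_c<s<2$. With the potential
\[
\mu(x)=\sum_{k\ge1}\frac{\cos(kx+k^4)}{k^s},
\]
the equation \eqref{NLS} is small-time globally exactly controllable in $H^s$.
\end{theorem}

For $s>1$ this potential is a H\"older continuous function. Both theorems follow from a criterion on $\mu$, stated in Theorem~\ref{THM:criterion}.

\begin{remark}
In \cite[Theorem 1.2]{BDR} one has $s_c<s<1$ and five potentials $(\mu^{\mathsf D},\mu^{\mathsf N},1,\cos x,\sin x)$, where $\mu^{\mathsf D}$ is odd, $\mu^{\mathsf N}$ is even, and both have Fourier coefficients of exact order $\jb k^{-s}$. The states have the form $\rho e^{i\theta}$ with $\rho>0$ and $\rho,\theta\in H^{s_1}$, $s_1>\max\{s,\frac12\}$, and $\kappa$ avoids a resonant set. The sums $\mu^{\mathsf D}+\mu^{\mathsf N}$ form an open subset of $\Fl^{s,\infty}$. Hence, by Theorem~\ref{THM:generic}, for a generic such pair one may drop the three smooth potentials, give the same intensity to the other two, and remove the restrictions on the states and on $\kappa$.
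\end{remark}

\begin{remark}
Some condition on $\mu$ is needed. Let $\kappa=0$ and let $\mu$ vanish on an open interval $I$. For $\varphi\in C_c^\infty(I)$ we have $|\frac d{dt}\jb{\psi,\varphi}|\le\|\psi\|_{L^2}\|\varphi''\|_{L^2}$, whatever the control, so there is a positive minimal time. Lower bounds on $|\hat\mu_k|$ do not rule this out. Indeed, one can cut off $\sum\jb k^{-s}\cos kx$ and $\sum\jb k^{-s}\sin kx$ near $x=0$, and correct finitely many coefficients by bumps with small support.
\end{remark}

\begin{remark}
Our results hold for the states of $H^\sigma$ with $\sigma\ge2$, since these belong to $H^s$. We do not know whether Theorem~\ref{THM:generic} extends to \emph{potentials} in $\Fl^{s,\infty}$ with $s\ge2$. Our controls have a primitive $U$ of size slightly above $k^{s-2}$, with $k\to\infty$. For $s\ge2$ the term $U^2|\mu'|^2$, which has a sign, is no longer negligible. This is the term behind the quadratic obstructions of \cite{Coron,BMP}.
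\end{remark}

\subsection{State of the art on bilinear control}

Local exact controllability of Schr\"odinger equations on an interval goes back to Beauchard \cite{Bea}. Beauchard and Laurent \cite{BL} showed that it follows from a linear test and a hidden smoothing effect, and Boussa\"id and Duca \cite{BD} lowered the regularity to $H^1$. For linear equations on an interval, global exact controllability in large time was obtained in \cite{Ner10}.

Global results in small time are more recent. They rely on the control of phases by saturation \cite{DN} and on the control of diffeomorphisms \cite{BP,BCP,N1}, and they use several potentials. The two results closest to ours are \cite[Theorem 1.2]{BDR}, recalled above, and a theorem of Nersesyan \cite[Theorem B]{N2}. The latter gives global exact controllability in any time on the unit sphere of $L^2$, for states in $H^2$. It uses the five potentials $1$, $\cos x$, $\sin x$, $\sum k^{-2}\cos kx$, $\sum k^{-2}\sin kx$, and assumes that the nonlinearity is defocusing or weakly focusing. Both proofs linearize the equation at a constant state, where the double eigenvalues call for two rough potentials and where the conditions on $\kappa$ arise.

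With a single control, small-time approximate controllability was obtained in \cite{BCC} for an example with a different drift operator, by passing through high energy levels. For the Laplacian with a multiplicative potential, we know of no earlier small-time global controllability result with one control, even an approximate one for $\kappa=0$.

\subsection{Techniques and scheme of the work}

Everything is expressed through the \emph{limit profiles} of $\mu$, which are the weak limits $w$ of $k^se^{-ikx}\mu$ as $k\to+\infty$. They are introduced in Section~\ref{SEC:prelim}.

\subsubsection{Approximate controllability of the low modes}
A large control oscillating at a frequency $k^2\pm\delta$, with $1\ll\delta\ll k$, barely populates the modes $\pm k$. At second order, it acts on the low modes as an operator $\pm B_w$ of rank at most two, with the sign of the detuning. This is the adiabatic elimination of quantum optics \cite{BPM}. Beauchard, Marbach and Perrin \cite{BMP} used a related sign change of the quadratic term to recover a missing direction in a local result. In Section~\ref{SEC:approx} we justify the effect for large controls, in the nonlinear equation and in $H^2$, by an expansion to high order. The new operators are then removed one at a time, in the manner of Agrachev and Sarychev \cite{AS}.

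\subsubsection{Exact controllability of the high modes}
Along a trajectory which is not stationary, one control can separate the modes $k$ and $-k$. In Section~\ref{SEC:high} we build such a trajectory from any nonzero state, using only small controls. The linear test then gives exact control of all but finitely many modes. In particular, every state can be steered exactly to a trigonometric polynomial, so that large controls are only ever applied to smooth states.

In Section~\ref{SEC:proofs} the two results are combined through Brouwer's theorem, an argument also familiar from \cite{AS}. The linearized equation never needs to be controllable, and this is why $\kappa$ is arbitrary.

\section{Preliminaries}\label{SEC:prelim}

\subsection{Notations and function spaces}

We normalize the measure of $\T$ to be $1$, and set $e_k=e^{ikx}$,
\[
(f,g)=\int_\T fg=\sum_k\hat f_{-k}\hat g_k,\qquad \jb{f,g}=(f,\bar g),\qquad \Nc(\psi)=\kappa|\psi|^{2m}\psi .
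\]
The space of trigonometric polynomials of degree at most $N$ is $E_N$. The projection onto it is $\Pb_N$, and $\Pb_N^\perp=1-\Pb_N$. We write $A$ for the Wiener algebra, with norm $\sum|\hat f_k|$, and $A^*$ for its dual, with norm $\sup|\hat f_k|$. Thus $H^1\subset A$, $A^*\subset H^{-1}$ and
\begin{equation}\label{agmon}
\|f\|_A^2\les\|f\|_{L^2}\|f\|_{H^1}.
\end{equation}
Let $\Vc$ be the real Banach space of Hermitian matrices $(V_{jl})_{j,l\in\Z}$ with norm $\sup|V_{jl}|<\infty$. They act on Fourier coefficients and map $A$ to $A^*$. Multiplication by $\mu$ belongs to $\Vc$.

The Bourgain space $X^{s,b}$ has norm $\big(\sum_k\jb k^{2s}\|e^{ik^2t}\hat f_k(t)\|_{H^b(\R)}^2\big)^{1/2}$, and $X_T^{s,b}$ is its restriction to $[0,T]$. For $b>\frac12$ we have $\sup_\tau\sum_j\jb{\tau+j^2}^{-2b}<\infty$. The Cauchy--Schwarz inequality then gives the two dual estimates
\begin{equation}\label{trace}
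\Big\|\int_0^T\beta f\,dt\Big\|_A\les\|\beta\|_{L^2(0,T)}\|f\|_{X_T^{0,b}},\qquad
\|(z,f(t))\|_{L^2(0,T)}\les\|z\|_{A^*}\|f\|_{X_T^{0,b}} .
\end{equation}

\subsection{Well-posedness}\label{SUB:WP}

From now on $s_c<s<2$ and $\mu\in\Fl^{s,\infty}(\T;\R)$. There are exponents $0<b'<\frac12<b<\frac34$ with $b+b'<1$ such that
\begin{align}
\|u\mu f\|_{X^{s,-b'}}&\les\|u\|_{L^2}\|\mu\|_{\Fl^{s,\infty}}\|f\|_{X^{s,b'}},\label{bil}\\
\|f_1\bar f_2f_3\cdots\bar f_{2m}f_{2m+1}\|_{X_T^{s,-b'}}&\les\prod_j\|f_j\|_{X_T^{s,b}},\label{multi}\\
\|f\|_{L^{4m}_tL^{2m}_x([0,T]\times\T)}&\les\|f\|_{X_T^{s,b}}.\label{strich}
\end{align}
The estimate \eqref{bil} is due to \cite{BDR}; a proof is recalled in Appendix~\ref{APP}. The estimate \eqref{multi} is due to Bourgain \cite{Bourgain}. The estimate \eqref{strich} is trivial for $m=1$. For $m\ge2$, interpolate Bourgain's embedding $X_T^{\eps,b}\subset L^6_{t,x}$ with $X_T^{0,b}\subset L^\infty_tL^2_x$ to reach $L_t^{4m}L_x^{2m/(m-1)}$, and apply the Sobolev embedding.

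By the contraction argument of \cite[Theorem 3.1]{BDR}, for $\psi(0)\in H^s$ and $u\in L^2$, the equation \eqref{NLS} has a local solution in $X_T^{s,b}\subset C([0,T];H^s)$. It is unique in $X_T^{s,b}$ and has constant mass. We call such a solution a \emph{trajectory}. The pairs $(\psi(0),u)$ whose trajectory exists on $[0,T]$ form an open set, on which the solution map is smooth. Trajectories can be concatenated. They can also be reversed: $\bar\psi(T-t)$ is a trajectory with control $u(T-t)$.

\subsection{Limit profiles of the potential}

Let $\Wc=\Wc(\mu)$ be the set of those $w\in A^*$ for which there is a sequence $k_n\to+\infty$ with
\begin{equation}\label{profile}
\hat w_j=\lim_{n\to\infty}k_n^s\,\hat\mu_{k_n+j}\qquad\text{for all }j\in\Z .
\end{equation}
This set is bounded in $A^*$, and it is compact for the convergence of each coefficient. It is stable under the shifts $w\mapsto w^q:=e_{-q}w$, $q\in\Z$. For $w\in A^*$ and $f\in A$ we set
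\[
B_wf=(w,f)\,\bar w+(\bar w,f)\,w,\qquad \Theta_k(w,f)=(w,f)\,e_k+(\bar w,f)\,e_{-k},
\]
so that $B_w\in\Vc$. We also set
\[
\Zc=\{\alpha w+\beta\bar w:\ w\in\Wc,\ |\alpha|^2+|\beta|^2=1\}.
\]
Finally, $\Kc\subset\Vc$ consists of the operators
\[
K_gf=(g,f)\,e_0+(e_0,f)\,g,\qquad K_*f=\hat f_1e_{-1}+\hat f_{-1}e_1,
\]
where $g$ is any real trigonometric polynomial with zero mean.

\begin{Assumptions}\ 
\begin{itemize}[leftmargin=3.2em]
\item[\HA] Every $K\in\Kc$ is the entrywise limit of a sequence of real linear combinations of the $B_w$, $w\in\Wc$, which is bounded in $\Vc$.
\item[\HE] For every complex plane $F\subset A$ there are $w\in\Wc$, $L\in\N$, $c>0$ and vectors $f_q\in F$, $|q|\le L$, such that
\[
\max_{|q|\le L}\big|\big(z,\Theta_{k+q}(w^q,f_q)\big)\big|\ge c\qquad\text{for all }z\in\Zc,\ k\in\Z .
\]
\end{itemize}
\end{Assumptions}

\begin{theorem}\label{THM:criterion}
Let $s_c<s<2$, and let $\mu\in\Fl^{s,\infty}(\T;\R)$ satisfy \HA\ and \HE. Then \eqref{NLS} is small-time globally exactly controllable in $H^s$.
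\end{theorem}

\section{Small-time approximate controllability of the low modes}\label{SEC:approx}

This section is devoted to the following result.

\begin{proposition}\label{PROP:approx}
Assume \HA. Let $T,r>0$ and $N\ge1$, and let $\phi_1,\phi_2$ lie on the sphere $S=\{\zeta\in E_N:\|\zeta\|_{L^2}=r\}$. There is a compact neighborhood $\mathcal D$ of $\phi_2$ in $S$ with the following property. For every $\eps>0$ there is a continuous map $\zeta\in\mathcal D\mapsto u_\zeta\in L^2(0,T)$ whose trajectories $\psi_\zeta$ from $\phi_1$ exist on $[0,T]$ and satisfy $\|\psi_\zeta(T)-\zeta\|_{H^s}\le\eps$.
\end{proposition}

\subsection{An extended control system}

Fix $T$, $\phi_1$ and a number $R>0$, to be chosen in Section~\ref{SUB:proofapprox}. Let $\Nc_R(\psi)=\vartheta(|\psi|^2)\Nc(\psi)$, where $\vartheta\in C_c^\infty(\R)$ equals $1$ on $[0,R^2]$. This is the real gradient of a bounded smooth function $\mathcal P$ on $\C$. For $V\in C_c^\infty((0,T);\Vc)$ we consider
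\begin{equation}\label{ext}
i\partial_t\psi=-\partial_x^2\psi+V(t)\psi+\Nc_R(\psi),\qquad\psi(0)=\phi_1 .
\end{equation}

\begin{lemma}\label{LEM:energy}\ 
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2em]
\item The problem \eqref{ext} has a unique solution $\psi_V\in C^\infty([0,T];H^1)$. It stays bounded in this space when $V$ stays bounded in $C^\infty([0,T];\Vc)$. If $\|V\|_{C^2}\le\Omega$ with $\Omega\ge1$, then $\|\psi_V\|_{C^1H^1}+\|\psi_V(T)\|_{H^3}\les\Omega^4$.
\item If $\tilde\psi\in C^1([0,T];H^1)$ starts from $\phi_1$ and solves \eqref{ext} up to an error $f$, then
\[
\|\psi_V-\tilde\psi\|_{L^\infty L^2}^2\les\|f\|_{L^\infty H^{-1}}\|\psi_V-\tilde\psi\|_{L^\infty H^1},
\]
with a constant independent of $V$.
\item Let $\psi=\psi_V$, and let $f\in C^\infty([0,T];H^{-1})$ vanish near $t=0$. Then
\begin{equation}\label{lin}
i\partial_ty=-\partial_x^2y+Vy+\Nc_R'(\psi)y+f
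\end{equation}
has a unique solution with $y(0)=0$. It satisfies $\|y\|_{C^pH^1}\les_p\|f\|_{C^{p+1}H^{-1}}$ for all $p$, uniformly for $V$ bounded in $C^\infty([0,T];\Vc)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (ii), and with it uniqueness, is the $L^2$ estimate for the difference, since $V$ is Hermitian and $\Nc_R$ is Lipschitz. The bounds in (i) and (iii) are proved on Galerkin approximations and pass to the limit. All time derivatives at $t=0$ are bounded independently of $V$, because $V$ vanishes near $0$.

The mass is conserved, and
\[
\frac d{dt}\Big[\|\psi_x\|_{L^2}^2+\jb{V\psi,\psi}+2\int\mathcal P(\psi)\Big]=\jb{V_t\psi,\psi}.
\]
By \eqref{agmon} this gives $\|\psi\|_{H^1}\les\Omega$ and $\|\psi\|_A\les\Omega^{1/2}$. Next, every solution of \eqref{lin} satisfies
\begin{align}
\frac d{dt}\|y\|_{L^2}^2&=2\Im\jb{\Nc_R'(\psi)y+f,y},\label{en1}\\
\frac d{dt}\Big[\|y_x\|_{L^2}^2+\Re\jb{Vy+\Nc'_R(\psi)y+2f,y}\Big]&=\Re\jb{V_ty+\Nc_R''(\psi)(\psi_t,y)+2f_t,y}.\label{en2}
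\end{align}
Take $y=\psi_t$ and $f=V_t\psi$, and set $y_0=1+\|y\|_{L^\infty L^2}$, $y_1=1+\|y\|_{L^\infty H^1}$. From \eqref{en1}, \eqref{agmon} and Gronwall's lemma we get $y_0^2\les\Omega^{3/2}(y_0y_1)^{1/2}$, that is, $y_0\les\Omega y_1^{1/3}$. From \eqref{en2} and $\|y\|_{L^3}^3\les y_0^{5/2}y_1^{1/2}$ we get
\[
y_1^2\les\Omega^{3/2}y_0y_1+y_0^{5/2}y_1^{1/2}\les\Omega^{5/2}y_1^{4/3}.
\]
Hence $y_1\les\Omega^4$. At $t=T$ the equation reads $\psi_{xx}=-i\psi_t+\Nc_R(\psi)$, which gives the $H^3$ bound.

For $p\ge2$, the function $y=\partial_t^p\psi$ solves \eqref{lin} with a source made of derivatives of lower order. By induction, $\|f\|_{H^{-1}}\les1$ and $\|f_t\|_{H^{-1}}\les1+\|y\|_{H^1}$. Then \eqref{en1}, \eqref{en2} and Gronwall's lemma bound $y$ in $H^1$. The same induction proves (iii).
\end{proof}

We write $V_n\leadsto V$ if $\psi_{V_n}\to\psi_V$ in $L^\infty([0,T]\times\T)$ and $\psi_{V_n}(T)\to\psi_V(T)$ in $H^2$.

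\begin{corollary}\label{COR:weak}
If $V_n$ is bounded in $C^\infty([0,T];\Vc)$ and converges entrywise to $V$, uniformly in $t$, then $V_n\leadsto V$.
\end{corollary}

\begin{proof}
By dominated convergence, $V_n-V\to0$ in the Hilbert--Schmidt norm from $H^1$ to $H^{-1}$, uniformly in $t$. Apply Lemma~\ref{LEM:energy}~(ii) with $\tilde\psi=\psi_V$, and interpolate with (i).
\end{proof}

\subsection{Controls oscillating near a high eigenvalue}

\begin{lemma}\label{LEM:raman}
Let $w\in\Wc$, $\iota\in\{-1,1\}$, $\chi\in C_c^\infty((0,T);\R)$ and $V\in C_c^\infty((0,T);\Vc)$. Set $V^*=V+\iota\chi^2B_w$ and assume that $\sup|\psi_{V^*}|<R$. There are numbers $a_k,\omega_k>0$, independent of $\chi$ and $V$, such that the controls
\[
u_k=\frac d{dt}\Big(\frac{2a_k}{\omega_k}\chi(t)\sin\omega_kt\Big)
\]
satisfy $V+u_k\mu\leadsto V^*$, as $k\to\infty$ along a sequence which defines $w$ in \eqref{profile}.
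\end{lemma}

\begin{proof}
Fix $0<\gamma<\min\{\frac12,2-s\}$ and an integer $M\ge300/\gamma$. We build an approximate solution which is a trigonometric polynomial in the fast variable $\theta=\omega t$. Its degree, and that of all the terms below, is at most an integer $n_0$ which depends only on $M$ and $m$. Implicit constants never depend on $k$.

\smallskip\noindent\textbf{Choice of the frequency.}
We take $\omega=k^2+\iota\delta$ with $\delta\in[k^\gamma,2k^\gamma]$. For each $1\le n\le n_0$, at most one square lies within $k^\gamma$ of the interval swept by $n\omega$, since the squares there are $\gtrsim k$ apart. We can therefore choose $\delta$ so that $|n\omega-l^2|\ge k^\gamma/(4n_0)$ for all $1\le n\le n_0$ and $l\in\Z$. Set
\[
\nu=\delta^{-1/2},\qquad a=k^s/\nu,\qquad \rho(0,l)=\jb l^2,\qquad\rho(n,l)=|n\omega-l^2|\quad(n\ne0).
\]
Then
\begin{equation}\label{rho}
\sum_l\rho(n,l)^{-1}\les\delta^{-1}+k^{-1}\log k\les\nu^2,\qquad 1\le|n|\le n_0 .
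\end{equation}

\smallskip\noindent\textbf{A change of gauge.}
Write $\mu=\mu^\flat+\mu^\sharp$, where $\mu^\flat$ contains the frequencies $|j|\le ck$ with $c=1/(10\sqrt{n_0})$. Let
\[
U(t,\theta)=2a\omega^{-1}\chi(t)\sin\theta,\qquad\Gamma=U\mu^\flat,\qquad W=2a\chi(t)\cos\theta\,\mu^\sharp .
\]
We have $a\|\mu^\sharp\|_{A^*}\les\nu^{-1}$ and, by the choice of $\gamma$,
\begin{equation}\label{gauge}
a\omega^{-1}\|\mu^\flat\|_{H^1}\les\nu^{-1}(k^{s-2}+k^{-1/2})\log k\les\nu .
\end{equation}
We look for $\tilde\psi=(e^{-i\Gamma}\Phi)|_{\theta=\omega t}$ with $\Phi=\Phi(t,\theta,x)$. Define
\begin{gather*}
\mathcal E(\Phi)=i\partial_t\Phi+\mathcal L\Phi-W\Phi-V\Phi-\mathcal R\Phi-\Nc(\Phi),\qquad\mathcal L=i\omega\partial_\theta+\partial_x^2,\\
\mathcal R=(2i\Gamma_x\partial_x+i\Gamma_{xx})+\Gamma_x^2+(\partial_tU)\mu^\sharp+\sum_{1\le p+q\le M}\frac{(i\Gamma)^p}{p!}\,V\,\frac{(-i\Gamma)^q}{q!}.
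\end{gather*}
Expanding $e^{i\Gamma}Ve^{-i\Gamma}$ to order $M$, we find, at $\theta=\omega t$,
\begin{equation}\label{residual}
i\tilde\psi_t+\tilde\psi_{xx}-(V+u_k\mu)\tilde\psi-\Nc(\tilde\psi)=e^{-i\Gamma}\big(\mathcal E(\Phi)+O_{A^*}(\nu^{M+1}\|\Phi\|_A)\big).
\end{equation}

\smallskip\noindent\textbf{Estimates.}
For $\Phi=\sum\hat\Phi_{n,l}e^{-in\theta}e_l$ with $|n|\le n_0$, set $\|\Phi\|_\pm^2=\sum\rho(n,l)^{\pm1}|\hat\Phi_{n,l}|^2$. The norms of $A$ and $A^*$ now stand for the $\ell^1$ and $\ell^\infty$ norms in $(n,l)$. Let $\Pi$ be the mean in $\theta$, and $\Pi^\perp=1-\Pi$. The symbol of $\mathcal L$ is $n\omega-l^2$. So on the range of $\Pi^\perp$ it has an inverse $G$, which is an isometry from $\|\cdot\|_-$ to $\|\cdot\|_+$. By \eqref{rho},
\begin{equation}\label{embed}
\begin{gathered}
\|\Pi\Phi\|_A+\nu^{-1}\|\Pi^\perp\Phi\|_A+\nu^{-2}\|\Pi^\perp\Phi\|_-\les\|\Phi\|_+,\\
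\|\Pi\Phi\|_-+\nu^{-1}\|\Pi^\perp\Phi\|_-\les\|\Phi\|_{A^*}.
\end{gathered}
\end{equation}
We claim that, as operators from $\|\cdot\|_+$ to $\|\cdot\|_-$, and together with all their derivatives in $t$,
\begin{equation}\label{ops}
W=O(1),\qquad\Pi^\perp W\Pi^\perp=O(\nu),\qquad V\Pi^\perp=O(\nu),\qquad\mathcal R=O(\nu).
\end{equation}
The first three bounds follow from \eqref{embed}, since $\Pi W\Pi=0$ and $W$ is $O(\nu^{-1})$ from $A$ to $A^*$. By \eqref{gauge}, the last three terms of $\mathcal R$ are $O(\nu)$ from $A$ to $A^*$.

The first term of $\mathcal R$ couples $(n',l')$ to $(n,l)$ only if $|n-n'|=1$ and $|l-l'|\le ck$. Its entries have size $a\omega^{-1}|(l-l')\hat\mu^\flat_{l-l'}|\,|l+l'|$. For such indices,
\[
\max\{\rho(n,l),\rho(n',l')\}\gtrsim l^2+l'^2 .
\]
This is clear if $\max\{l^2,l'^2\}\ge2n_0\omega$. Otherwise $|l^2-l'^2|\le\omega/2$ by the choice of $c$, and so $\rho(n,l)+\rho(n',l')\ge\omega/2$. The squared Hilbert--Schmidt norm of this term is therefore
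\[
\les a^2\omega^{-2}\sum|(l-l')\hat\mu^\flat_{l-l'}|^2\big(\rho(n,l)^{-1}+\rho(n',l')^{-1}\big)\les\nu^2 .
\]
This proves \eqref{ops}.

\smallskip\noindent\textbf{The effective operator.}
On functions independent of $\theta$ we have $\Pi WGW=\chi^2B^{(k)}$, where
\[
B^{(k)}=a^2\mu^\sharp\big[(\omega+\partial_x^2)^{-1}+(-\omega+\partial_x^2)^{-1}\big]\mu^\sharp\in\Vc .
\]
The modes $\pm k$ in the first resolvent contribute the operator
\[
f\mapsto\iota k^{2s}\sum_\pm\jb{\mu^\sharp f,e_{\pm k}}\,\mu^\sharp e_{\pm k}.
\]
It is bounded in $\Vc$, and it converges entrywise to $\iota B_w$ by \eqref{profile}. The other terms are $O(\delta k^{-1}\log k)$ in $\Vc$. By Corollary~\ref{COR:weak}, $V^{(k)}:=V+\chi^2B^{(k)}\leadsto V^*$. The function $\phi=\psi_{V^{(k)}}$ is bounded in $C^\infty([0,T];H^1)$, and for large $k$ its modulus stays below a constant smaller than $R$. It remains to compare $\psi:=\psi_{V+u_k\mu}$ with $\phi$.

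\smallskip\noindent\textbf{Expansion to order $M$.}
We write $O_\pm(\lambda)$ for a function whose derivatives in $t$ of every order are $O(\lambda)$ in $\|\cdot\|_\pm$. Let $\Phi^1=\phi+GW\phi$. By \eqref{embed}, \eqref{ops} and the equation for $\phi$,
\[
\Phi^1=O_+(1),\qquad\mathcal E(\Phi^1)=\chi^2B^{(k)}\phi-\Pi WGW\phi+O_-(\nu)=O_-(\nu).
\]
Suppose that $\Phi^j=\Phi^1+O_+(\nu)$ and that $\mathsf r:=\mathcal E(\Phi^j)=O_-(\nu^j)$. Suppose also that $\Phi^j=\phi$ near $t=0$, and that $\Pi^\perp\Phi^j=0$ outside the support of $\chi$. Then $\mathsf r=0$ near $t=0$, and $\Pi^\perp\mathsf r=0$ outside the support of $\chi$. Let $y$ solve
\[
iy_t+y_{xx}-V^{(k)}y-\Nc'(\phi)y=-\Pi\mathsf r-\Pi WG\Pi^\perp\mathsf r,\qquad y(0)=0,
\]
and set
\[
\Xi=y+G(Wy-\Pi^\perp\mathsf r),\qquad\Phi^{j+1}=\Phi^j+\Xi .
\]
By Lemma~\ref{LEM:energy}~(iii) and \eqref{ops}, $\Xi=O_+(\nu^j)$. In the algebra $A$ we have $\Phi^j-\phi=O(\nu)$ and $\Xi-y=O(\nu^{j+1})$, with all time derivatives. Hence
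\[
\Nc(\Phi^{j+1})-\Nc(\Phi^j)=\Nc'(\phi)y+O_-(\nu^{j+1}).
\]
The terms $\partial_t\Pi^\perp\Xi$, $\Pi^\perp W\Pi^\perp\Xi$, $V\Pi^\perp\Xi$ and $\mathcal R\Xi$ are also $O_-(\nu^{j+1})$. What remains is
\begin{align*}
\mathcal E(\Phi^{j+1})={}&\mathsf r+\big[iy_t+y_{xx}-Vy-\Nc'(\phi)y-\Pi WG(Wy-\Pi^\perp\mathsf r)\big]\\
&+\big[(Wy-\Pi^\perp\mathsf r)-Wy\big]+O_-(\nu^{j+1})=O_-(\nu^{j+1}).
\end{align*}
The two support properties are preserved, so the induction continues up to $\Phi=\Phi^M$.

\smallskip\noindent\textbf{Conclusion.}
We have $\tilde\psi(0)=\phi_1$ and $\|\tilde\psi-\phi\|_A\les\nu$, so $|\tilde\psi|<R$. Since $k^{-2}\jb l^2\les\rho(n,l)\les k^2\jb l^2$, we have $\|\tilde\psi\|_{H^1}\les k$, and the error \eqref{residual} is $O(k\nu^M)=O(k^{-149})$ in $H^{-1}$. Also $\|V+u_k\mu\|_{C^2}\les k^7$. Lemma~\ref{LEM:energy} gives
\[
\|\psi\|_{L^\infty H^1}+\|\psi(T)\|_{H^3}\les k^{28},\qquad\|\psi-\tilde\psi\|_{L^\infty L^2}\les k^{-60}.
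\]
By \eqref{agmon}, $\psi-\phi\to0$ uniformly.

Near $t=T$ we have $\tilde\psi=\Pi\Phi=\phi+O(\nu)$ in $C^1H^1$. Set
\[
\varphi=(1-\partial_x^2)^{-1}\big(\tilde\psi+i\tilde\psi_t-\Nc(\tilde\psi)\big)(T).
\]
The same formula applied to $\phi$ returns $\phi(T)$, so $\|\varphi-\phi(T)\|_{H^3}\les\nu$. By \eqref{residual}, $\|\varphi-\tilde\psi(T)\|_{H^1}\les k^{-149}$. Interpolating between $L^2$ and $H^3$, we obtain $\|\psi(T)-\varphi\|_{H^2}\les k^{-20+56/3}\to0$. Hence $\psi(T)-\phi(T)\to0$ in $H^2$.
\end{proof}

The estimates of this section only involve finitely many $C^p$ norms of $V$ and $\chi$, and the gap $R-\sup|\psi_{V^*}|$. So the convergences in Corollary~\ref{COR:weak} and Lemma~\ref{LEM:raman} are uniform when the data depend continuously on a parameter in a compact set, provided this gap is bounded below.

\subsection{Proof of Proposition~\ref{PROP:approx}}\label{SUB:proofapprox}

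\begin{proof}
\textbf{A Lie algebra.}
The operators $-iK_*$ and $-iK_g$, $g\in E_N$, generate $\mathfrak{su}(E_N)$. To see this, use an orthonormal basis $(ie_0,g_1,\dots,g_{2N})$ with $g_j$ real. The operator $-iK_{g_j}$ generates the real rotations of the plane $(ie_0,g_j)$, and these generate $\mathfrak{so}(2N+1)$. The matrix of $K_*$ is real, symmetric, traceless and nonzero. Since $\mathfrak{so}(2N+1)$ acts irreducibly on the traceless real symmetric matrices, the claim follows.

The group $SU(E_N)$ is transitive on $S$. By the orbit theorem \cite{Sus}, a finite product of exponentials $e^{-i\alpha K}$ of the above operators sends $\phi_1$ to the constant $r$. By the same theorem, a second product, with times $\alpha$ depending continuously on $\zeta$ in a compact neighborhood $\mathcal D$ of $\phi_2$, sends the constant $re^{-i\kappa r^{2m}T}$ to $\zeta$.

\smallskip\noindent\textbf{Short pulses.}
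Let $\chi\in C_c^\infty((0,1))$ be real with $\int\chi^2=1$. Replace each factor $e^{-i\alpha K}$ by a pulse $\alpha\tau^{-1}\chi^2((t-t_0)/\tau)K$ of length $\tau$. Place the first group of pulses consecutively at the beginning of $(0,T)$, and the second group at the end. This defines $V_\zeta(t)$.

Consider \eqref{ext} with $V=V_\zeta$ and the original nonlinearity $\Nc$. The operators $K$ are bounded on $H^4$. So, as $\tau\to0$, the solution stays bounded in $H^4$ during the pulses, and each pulse acts as $e^{-i\alpha K}+O(\tau)$ in $H^2$. Between the two groups, the solution stays close to the exact solution $re^{-i\kappa r^{2m}t}$. We fix $\tau$ so that the final state is within $\eps/3$ of $\zeta$ in $H^2$, for all $\zeta\in\mathcal D$. We then take $R$ larger than $1$ plus the supremum of all these solutions.

\smallskip\noindent\textbf{Reduction to one control.}
By \HA\ and Corollary~\ref{COR:weak}, we may replace each $K$ by a real combination of operators $B_w$, at the cost of a further error $\eps/3$. Write each coefficient $\alpha(\zeta)$ as $(\alpha(\zeta)+C)-C$ with $C$ large. The new operator then takes the form
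\[
\sum_{j=1}^J\iota_j\,\chi_{j,\zeta}(t)^2B_{w_j},\qquad \iota_j=\pm1,\quad w_j\in\Wc,
\]
with $\chi_{j,\zeta}$ continuous in $\zeta$. We apply Lemma~\ref{LEM:raman} $J$ times. Each time, $V$ is the sum of the remaining terms and of the controls already introduced, and we allow an error $\eps/(3J)$. At each step we keep $\sup|\psi|<R$ uniformly in $\zeta$. We end with $V=u_\zeta\mu$, where $u_\zeta\in C_c^\infty((0,T))$ is continuous in $\zeta$. The solution $\psi_\zeta$ solves \eqref{NLS}, and $\|\psi_\zeta(T)-\zeta\|_{H^2}\le\eps$.

It remains to check that $\psi_\zeta$ is a trajectory. The equation gives $\partial_x^2\psi_\zeta\in C^\infty([0,T];A^*)$, so $\psi_\zeta\in C^\infty([0,T];\Fl^{2,\infty})$. Since $\Fl^{2,\infty}\cdot\Fl^{s,\infty}\subset\Fl^{s,\infty}$, it then gives $\psi_\zeta\in C^\infty([0,T];\Fl^{s+2,\infty})$. This space is contained in $C^\infty([0,T];H^{s+2b})\subset X_T^{s,b}$, because $b<\frac34$.
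\end{proof}

\section{Exact controllability of the high modes}\label{SEC:high}

\begin{proposition}\label{PROP:high}
Assume \HA\ and \HE. Let $\psi_1\in H^s\setminus\{0\}$ and $T_0>0$. There is $T\in(0,T_0]$ with the following property. For every large $N$, there are a ball $\mathcal B$ centered at $0$ in $\Pb_N^\perp H^s$ and a continuous map $h:\mathcal B\to E_N$ such that every state $y+h(y)$, $y\in\mathcal B$, is reachable from $\psi_1$ in time $T$.
\end{proposition}

\subsection{The linearized system}

Let $\psi$ be a trajectory on $[0,T]$ with control $u$. Its derivative with respect to the control, in the direction $v$, is the solution $\xi=\xi[v]\in X_T^{s,b}$ of
\[
i\partial_t\xi=-\partial_x^2\xi+u\mu\xi+\Nc'(\psi)\xi+v\mu\psi,\qquad\xi(0)=0 .
\]
Set
\[
\lambda(t)=\hat\mu_0u(t)+(m+1)\kappa\int_\T|\psi(t)|^{2m},\qquad\Lambda(t)=\int_0^t\lambda,\qquad g_k(t)=\jb k^se^{i\Lambda(t)}\jb{\mu\psi(t),e_k}.
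\]
By \eqref{strich}, $\lambda\in L^2(0,T)$. Since $\jb k^s|\hat\mu_{k-j}|\les\jb j^s$, the estimate \eqref{trace} gives $\|g_k\|_{L^2}\les\|\psi\|_{X_T^{s,b}}$ uniformly in $k$. Along a sequence \eqref{profile}, and for each fixed $q$,
\begin{equation}\label{gk}
g_{k_n+q}\to e^{i\Lambda}(w^q,\psi),\qquad g_{-k_n-q}\to e^{i\Lambda}(\overline{w^q},\psi)\qquad\text{in }L^2(0,T).
\end{equation}
This is clear when $\psi$ is replaced by a trigonometric polynomial in $x$, and follows in general by density.

\begin{lemma}\label{LEM:compact}
There is a compact operator $\mathcal C:L^2((0,T);\R)\to C([0,T];H^s)$ such that
\[
\jb k^s\,\widehat{\big(\xi[v]-\mathcal Cv\big)}_k(t)=-ie^{-i\Lambda(t)-ik^2t}\int_0^tv(t')e^{ik^2t'}g_k(t')\,dt' .
\]
\end{lemma}

\begin{proof}
Let $\mathcal M\xi=u\mu\xi+\Nc'(\psi)\xi-\lambda\xi$. As $\Lambda\in H^1(0,T)$, the Duhamel operator of $-\partial_x^2+\lambda(t)$ is bounded from $X_T^{s,b-1}$ to $X_T^{s,b}$. It thus suffices to prove that $\mathcal M:X_T^{s,b}\to X_T^{s,b-1}$ is compact.

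We work with extensions of $\xi$ supported in a fixed time interval. By \eqref{bil}--\eqref{strich}, $\mathcal M$ depends continuously on $(u,\psi)\in L^2\times X_T^{s,b}$ in operator norm. So we may assume that $u$ and $\psi$ have smooth, compactly supported Fourier transforms. Then $\mathcal M$ is bounded from $X^{s,b'}$ to $X^{s,-b'}$. Let $\mathbf Q$ be the Fourier cutoff to $|\tau+k^2|\le L$. Since $b>b'$ and $b-1<-b'$, we have $\mathbf Q\mathcal M\mathbf Q\to\mathcal M$ in norm as $L\to\infty$.

Now $\mathbf Q\mathcal M\mathbf Q$ couples the mode $j$ to the mode $k$ only if $|k^2-j^2|$ or $k^2+j^2$ is bounded. Apart from finitely many pairs, this forces $k=\pm j$. For large $|j|$, the coupling $k=j$ is exactly cancelled by $\lambda$. The coupling $k=-j$ is given by $u\hat\mu_{-2j}$, which tends to $0$. Hence $\mathbf Q\mathcal M\mathbf Q$ is the norm limit of its restrictions to finitely many modes, and these are compact by Rellich's theorem.
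\end{proof}

For $0<t\le T$, define the complex vector space
\[
F_t(\psi)=\Big\{\int_0^t\beta(t')\psi(t')\,dt':\ \beta\in L^2((0,t);\C)\Big\}.
\]
It is contained in $A$ by \eqref{trace}. We call the trajectory \emph{nondegenerate} if no $z\in\Zc$ annihilates $F_T(\psi)$.

\begin{lemma}\label{LEM:onto}
If $\psi$ is nondegenerate, then for large $N$ the map $v\mapsto\Pb_N^\perp\xi[v](T)$, from $L^2((0,T);\R)$ to $\Pb_N^\perp H^s$, has a right inverse whose norm is bounded independently of $N$.
\end{lemma}

\begin{proof}
By \eqref{gk} and compactness, there is $c_0>0$ such that
\begin{equation}\label{indep}
\|\alpha g_k+\beta g_{-k}\|_{L^2}^2\ge c_0(|\alpha|^2+|\beta|^2)\qquad\text{for all large }k .
\end{equation}
Indeed, otherwise $(z,\psi(t))=0$ for almost every $t$, for some $z\in\Zc$.

By Lemma~\ref{LEM:compact}, and since $\|\Pb_N^\perp\mathcal C\|\to0$, it suffices to treat the map $v\mapsto(\int_0^Tve^{ik^2t}g_k)_{|k|>N}\in\ell^2$. Its real adjoint is
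\[
c\mapsto\Re\sum_{k>N}e^{ik^2t}h_k,\qquad h_k=\bar c_kg_k+\bar c_{-k}g_{-k},
\]
and we must bound it from below. In the definition of $g_k$, replace $e^{i\Lambda}\psi$ by a trigonometric polynomial in $x$, smooth in $t$, at distance $\eps$ in $X_T^{s,b}$. By \eqref{bil} this changes the map by $O(\eps)$ in norm, uniformly in $N$. By \eqref{trace} it changes each $g_k$ by $O(\eps)$ in $L^2$. The new $g_k$ are bounded in $C^1([0,T])$. Integration by parts and Schur's test then give
\[
\Big\|\Re\sum_{k>N}e^{ik^2t}h_k\Big\|_{L^2}^2=\frac12\sum_{k>N}\|h_k\|_{L^2}^2+O_\eps\Big(\frac{\log N}N\Big)\|c\|_{\ell^2}^2,
\]
because $\sum_{l\ne k}|k^2-l^2|^{-1}+\sum_l(k^2+l^2)^{-1}\les k^{-1}\log k$, where the sums run over $l\geq1$. We conclude with \eqref{indep}, taking $\eps$ small and then $N$ large.
\end{proof}

\subsection{Construction of a nondegenerate trajectory}

\begin{lemma}\label{LEM:excite}
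Let $\psi$ be a trajectory on $[0,T]$ whose control $u$ vanishes on $(t_1,t_2)$, where $0<t_1<t_2\le T$. Let $w\in\Wc$, $\eps>0$, and $f_q\in F_{t_1}(\psi)$ for $|q|\le L$. There are an integer $k\ge1/\eps$ and a trajectory $\psi'$ from $\psi(0)$, whose control equals $u$ on $(t_1,T)$, such that $\|\psi'-\psi\|_{X_T^{s,b}}\le\eps$ and
\[
\operatorname{dist}_A\big(\Theta_{k+q}(w^q,f_q),\,F_{t_2}(\psi')\big)\le\eps,\qquad|q|\le L .
\]
\end{lemma}

\begin{proof}
Write $f_q=\int_0^{t_1}\beta_q\psi$, and extend $\beta_q$ by zero. Let $k\to\infty$ along a sequence defining $w$, and set
\[
v_k=2\Re\sum_{|q|\le L}\beta_q(t)\,e^{-i\Lambda(t)-i(k+q)^2t}.
\]
These functions are bounded and tend weakly to $0$ in $L^2$, so $\mathcal Cv_k\to0$. For small $\eta>0$, the control $u+\eta v_k$ has a trajectory $\psi'=\psi+\eta\xi[v_k]+O(\eta^2)$ in $X_T^{s,b}$, uniformly in $k$.

Fix $q$ and let $l=k+q$. Note that $l^s\hat\psi_{\pm l}(t)\to0$ uniformly in $t$. By Lemma~\ref{LEM:compact}, \eqref{gk} and the Riemann--Lebesgue lemma, uniformly on $[t_1,t_2]$,
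\begin{equation}\label{modes}
l^se^{il^2t}\big(\hat\psi'_l\,e_l+\hat\psi'_{-l}\,e_{-l}\big)=-i\eta e^{-i\Lambda(t)}\Theta_l(w^q,f_q)+O(\eta^2)+o(1).
\end{equation}
Choose $\chi\in C_c^\infty((t_1,t_2);\C)$ with $-i\int\chi e^{-i\Lambda}=1$, and consider the vector
\[
\eta^{-1}l^s\int\chi e^{il^2t}\psi'\,dt\in F_{t_2}(\psi').
\]
By \eqref{modes}, its modes $\pm l$ add up to $\Theta_l(w^q,f_q)+O(\eta)+\eta^{-1}o(1)$.

To bound the other modes, set $b_1=b$ if $s\le1$ and $b_1=1$ if $s>1$. Then $s<2b_1$, and $\chi\psi'$ is bounded in $X^{s,b_1}$. Indeed, for $s>1$ we have $(i\partial_t+\partial_x^2)\psi'=\Nc(\psi')\in L^\infty H^s$ on $(t_1,t_2)$. Therefore
\[
l^s\sum_{j\ne\pm l}\Big|\int\chi e^{il^2t}\hat\psi'_j\,dt\Big|\les l^s\Big(\sum_{j\ne\pm l}\jb j^{-2s}\jb{l^2-j^2}^{-2b_1}\Big)^{1/2}.
\]
In the square of the right-hand side, the range $|j|\ge l/2$ contributes $O(l^{-2b_1})$. The range $|j|<l/2$ contributes $O(l^{2s-4b_1}+l^{1-4b_1}\log l)$. Both tend to $0$. We conclude by taking $\eta$ small and then $k$ large.
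\end{proof}

\begin{proof}[Proof of Proposition~\ref{PROP:high}]
Choose $T\le T_0$ such that the trajectory $\psi$ from $\psi_1$ with zero control exists on $[0,T]$. Pick $f\ne0$ in $F_{T/3}(\psi)$. Some $K\in\Kc$ has $Kf\ne0$. By \HA, some $w\in\Wc$ has $B_wf\ne0$, and so $\|\Theta_k(w,f)\|_A$ is a positive constant for $k\geq1$.

Apply Lemma~\ref{LEM:excite} with $L=0$ and $(t_1,t_2)=(T/3,2T/3)$. The space $F_{2T/3}(\psi')$ contains a vector close to $f$, by \eqref{trace}, and a vector close to $\Theta_k(w,f)$ with $k$ large. So it contains a plane $F$.

Apply Lemma~\ref{LEM:excite} again, to $\psi'$ with $(t_1,t_2)=(2T/3,T)$, and with the data $w,L,f_q$ that \HE\ attaches to $F$. Since $\Zc$ is bounded in $A^*$, the resulting trajectory is nondegenerate when $\eps$ is small. Call $u$ its control.

Let $\Psi$ be the map which sends a control near $u$ to the state reached from $\psi_1$ at time $T$. Let $R_N$ be the right inverse given by Lemma~\ref{LEM:onto}. The map $y'\mapsto\Pb_N^\perp\Psi(u+R_Ny')$ on $\Pb_N^\perp H^s$ has the identity as its differential at $0$, and its second derivative is bounded near $0$ uniformly in $N$. It therefore has a continuous right inverse $y\mapsto y'(y)$ on a ball centered at $\Pb_N^\perp\Psi(u)$, whose radius does not depend on $N$. For large $N$, this ball contains a ball $\mathcal B$ centered at $0$. Set $h(y)=\Pb_N\Psi(u+R_Ny'(y))$.
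\end{proof}

\section{Proofs of Theorems~\ref{THM:criterion}, \ref{THM:generic} and \ref{THM:explicit}}\label{SEC:proofs}

\begin{proof}[Proof of Theorem~\ref{THM:criterion}]
Let $T>0$ and $r=\|\psi_1\|_{L^2}=\|\psi_2\|_{L^2}$. We may assume $r>0$. Apply Proposition~\ref{PROP:high} to $\psi_1$ and to $\bar\psi_2$, with $T_0=T/3$ and a common $N$. In a time $T_1\le T/3$, the state $\psi_1$ is steered to some $\phi_1\in E_N$. Reversing time, we also get $T_2\le T/3$ and a continuous map $h:\mathcal B\to E_N$ such that every state $y+h(y)$, $y\in\mathcal B$, is steered to $\psi_2$ in time $T_2$. By conservation of mass,
\begin{equation}\label{mass}
\|h(y)\|_{L^2}^2=r^2-\|y\|_{L^2}^2 .
\end{equation}

Apply Proposition~\ref{PROP:approx} to $\phi_1$ and $\phi_2=h(0)$, with the time $T'=T-T_1-T_2$. Shrinking $\mathcal D$, we identify it with the closed unit ball in a chart of $S$ centered at $\phi_2$. Let $\pi$ be the radial projection onto $S$, and set
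\[
y_\zeta=\Pb_N^\perp\psi_\zeta(T'),\qquad p_1(\zeta)=\pi\big(\Pb_N\psi_\zeta(T')\big),\qquad p_2(\zeta)=\pi\big(h(y_\zeta)\big).
\]
For small $\eps$, the maps $p_1,p_2$ are well defined and continuous, with $|p_1(\zeta)-\zeta|\le\frac12$ and $|p_2(\zeta)|\le\frac12$. By Brouwer's theorem, $\zeta\mapsto\zeta-p_1(\zeta)+p_2(\zeta)$ has a fixed point $\zeta$, at which $p_1=p_2$. By \eqref{mass} and conservation of mass, $\Pb_N\psi_\zeta(T')$ and $h(y_\zeta)$ have the same norm. Hence they are equal, and $\psi_\zeta(T')=y_\zeta+h(y_\zeta)$. Concatenating the three controls steers $\psi_1$ to $\psi_2$ in time $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:generic}]
We show that \HA\ and \HE\ hold on a residual set. The map $\mu\mapsto(\hat\mu_0,(x_k)_{k\ge1})$, with $x_k=k^s\hat\mu_k$, identifies $\Fl^{s,\infty}(\T;\R)$ with $\R\times\ell^\infty$. The profiles are the cluster points of the shifts of $(x_k)$. Passing to subsequences, we see that $\Wc(\mu)$ is a Lipschitz function of $\mu$ for the Hausdorff distance in $A^*$.

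\smallskip\noindent\textbf{A first open dense set.}
For $X=(X_{-1},X_0,X_1)\in\C^3$ set $\sigma_M(X)=\Im\big[(X_{-1}\bar X_0^2X_1)^M\big]$. Let $\mathcal O$ be the set of $\mu$ for which there are $M\in\N^*$ and $c>0$ such that $\sigma_M(\hat w_{-1},\hat w_0,\hat w_1)\ge c$ for all $w\in\Wc$. This set is open. It is dense, because a small perturbation ensures that $|x_k|\ge\eps$ and $x_k^M\in e^{i\pi k^2/4}\R_+$, with $M$ large. Then $\sigma_M\ge\eps^{4M}$.

Let $\mu\in\mathcal O$ and $z=\alpha w+\beta\bar w\in\Zc$. Three consecutive coefficients of $z$ form a vector $\alpha X+\beta X'$. Here $X$ comes from a shift of $w$, and $X'$ from a shift of $w$ reversed and conjugated. So $\sigma_M(X)\ge c$ and $\sigma_M(X')\le-c$. Since $\sigma_M(\lambda X)=|\lambda|^{4M}\sigma_M(X)$, the vectors $X$ and $X'$ are independent. By compactness,
\begin{equation}\label{window}
\inf_{z\in\Zc,\ l\in\Z}\ \max_{|q|\le1}|\hat z_{l+q}|>0 .
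\end{equation}

\smallskip\noindent\textbf{Arithmetic progressions of profiles.}
Let $p$ be a trigonometric polynomial with coefficients in $\mathbb Q+i\mathbb Q$, and let $n\ge1$. Let $\mathcal O_{p,n}$ be the set of $\mu$ for which there are $\eps\in(0,1)$ and $w_0,\dots,w_6\in\Wc$ with
\[
\|w_j-w_0-j\eps p\|_{A^*}<\eps^6/n,\qquad 0\le j\le6 .
\]
This set is open. To see that it is dense, take a lacunary sequence defining a profile $w$, and split it into seven infinite subsequences. For $k$ in the $j$-th one, add $j\eps\hat p_l$ to $x_{k+l}$ for all $l$. This perturbation has size $O(\eps)$, and it creates the profiles $w+j\eps p$.

Let $\mathcal G_s=\mathcal O\cap\bigcap_{p,n}\mathcal O_{p,n}$ and $\mu\in\mathcal G_s$. Let $Q$ be a continuous homogeneous real polynomial of degree $d\le6$ on $A^*$, with values in a Banach space. Then
\[
Q(p)=\frac1{d!\,\eps^d}\sum_{j=0}^d(-1)^{d-j}\binom djQ(w_0+j\eps p).
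\]
Replacing $w_0+j\eps p$ by $w_j$ changes the right-hand side by $O(1/n)$. Hence
\begin{equation}\label{span}
Q(p)\in\overline{\operatorname{span}_\R}\,\{Q(w):w\in\Wc\}
\end{equation}
for rational $p$, and by continuity for every trigonometric polynomial $p$.

\smallskip\noindent\textbf{Verification of the assumptions.}
Taking $Q(w)=B_w\in\Vc$ in \eqref{span} gives \HA, since $K_g=\frac14(B_{g+1}-B_{g-1})$ and $K_*=B_{\cos}-B_{\sin}$.

For \HE, let $(f,g)$ be a basis of $F$, and set
\[
D(w)=(w,f)(\bar w,g)-(\bar w,f)(w,g).
\]
For real $p_1,p_2$ we have $D(p_1+ip_2)=2i[(p_2,f)(p_1,g)-(p_1,f)(p_2,g)]$. As $f$ and $g$ are independent, $D$ does not vanish identically on $E_N$ for large $N$. The same then holds for the product $Q(w)=D(w^{-1})D(w^0)D(w^1)$ over the three shifts of $w$, which has degree $6$. By \eqref{span}, $Q(w)\ne0$ for some $w\in\Wc$. For $|q|\le1$ we can thus choose $f_q\in F$ with $(w^q,f_q)=1$ and $(\overline{w^q},f_q)=0$. Then $(z,\Theta_{k+q}(w^q,f_q))=\hat z_{-k-q}$, and \HE\ follows from \eqref{window}.
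\end{proof}

\begin{proof}[Proof of Theorem~\ref{THM:explicit}]
Rescaling the control, we may assume $k^s\hat\mu_k=e^{ik^4}$. By Weyl's theorem \cite{Weyl}, the sequence $(k^4,4k^3,6k^2,4k)$ is equidistributed modulo $2\pi$. Hence $\Wc$ consists of all $w$ such that
\[
\hat w_j=e^{i\varphi(j)},\qquad\varphi(j)=j^4+\beta_3j^3+\beta_2j^2+\beta_1j+\beta_0,\qquad\beta_0,\dots,\beta_3\in\T .
\]

\smallskip\noindent\textbf{Assumption \HA.}
The entries of $B_w$ are $e^{i(\varphi(j)-\varphi(l))}+e^{i(\varphi(-l)-\varphi(-j))}$. Let $p\ne q$ be integers and $c\in\C$. The pair $(p,q)$ is determined by $p-q$ and $p^2-q^2$. So, writing $\mathsf E_{jl}$ for the matrix units,
\[
\int_{\T^4}2\Re\big(ce^{-i(\varphi(p)-\varphi(q))}\big)B_w\,d\beta=c\,(\mathsf E_{p,q}+\mathsf E_{-q,-p})+\bar c\,(\mathsf E_{q,p}+\mathsf E_{-p,-q}).
\]
For $q=0$ this is $K_g$ with $g=ce_p+\bar ce_{-p}$. For $(p,q,c)=(1,-1,\frac12)$ it is $K_*$. The Riemann sums of these integrals are bounded in $\Vc$ and converge entrywise, which proves \HA.

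\smallskip\noindent\textbf{Assumption \HE.}
Take $\hat w_j=e^{ij^4}$, and $f_q=f$ for a fixed $f\in F$ with $\hat f_{j_0}\ne0$ for some $j_0$. Any $z\in\Zc$ has coefficients $\hat z_l=\alpha e^{i\varphi(l)}+\beta e^{-i\varphi(-l)}$, with $\varphi$ as above and $|\alpha|^2+|\beta|^2=1$. The quantity $Y_q=(z,\Theta_{k+q}(w^q,f))$ equals
\begin{align*}
\sum_j\hat f_j\Big(&\alpha e^{i[\varphi(-k-q)+(q-j)^4]}+\beta e^{i[-\varphi(k+q)+(q-j)^4]}\\
&+\alpha e^{i[\varphi(k+q)-(q+j)^4]}+\beta e^{-i[\varphi(-k-q)+(q+j)^4]}\Big).
\end{align*}
Multiply by $e^{-i[\varphi(-k-q)+(q-j_0)^4]}$ and average over $|q|\le L$. One term gives $\alpha\hat f_{j_0}$. In every other term, the phase is a polynomial in $q$ of degree $3$ or $4$, whose leading coefficient is a nonzero integer independent of $k$ and $\varphi$. By Weyl's estimate, the average of such a term tends to $0$ as $L\to\infty$, uniformly in the lower order coefficients.

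Since $f\in A$, the average of the whole sum tends to $\alpha\hat f_{j_0}$, uniformly in $k$ and $z$. In the same way, multiplying by $e^{i[\varphi(-k-q)+(q+j_0)^4]}$ yields $\beta\hat f_{j_0}$. Hence $\max_{|q|\le L}|Y_q|\ge|\hat f_{j_0}|/2$ for large $L$, which is \HE.
\end{proof}

\appendix

\section{The bilinear estimate}\label{APP}

We recall why \eqref{bil} holds, following \cite[Section 3.1]{BDR}. Since $\jb k^s\les\jb j^s+\jb{k-j}^s$, duality reduces the estimate to a bound on
\[
\sum_{j,k}\big(\jb j^{-s}+\jb{k-j}^{-s}\big)\iint|\hat u(\sigma'-\sigma+j^2-k^2)|\,F_j(\sigma)G_k(\sigma')\,d\sigma\,d\sigma' .
\]
Here $F,G\ge0$ belong to $\ell^2L^2$ and are localized to dyadic ranges $\jb\sigma\sim L_1$ and $\jb{\sigma'}\sim L_2$. It suffices to obtain the bound $(L_1L_2)^{b''}\|u\|_{L^2}\|F\|\|G\|$ with some $b''<\frac12$. Let $L_-\le L_+$ be the smaller and the larger of $L_1,L_2$. By Young's inequality, the pairs $k=\pm j$ give the factor $L_-^{1/2}\le(L_1L_2)^{1/4}$.

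We cover the other pairs by sets $\Sigma$ of two kinds, with $D$ dyadic. For the first weight we take $\Sigma=\{\jb j\sim D\}$. For the second we take $\Sigma=\{j\in I,\ |k-j|\sim D\}$, where $I$ runs over a partition of $\Z$ into intervals of length $D$. By the Cauchy--Schwarz inequality, the sum over $\Sigma$ gives the factor $D^{-s}(L_-n_\Sigma)^{1/2}$, where
\[
n_\Sigma=\sup_\tau\#\{(j,k)\in\Sigma:\ k\neq\pm j,\ |k^2-j^2-\tau|\les L_+\}.
\]

For $n\ne0$, the equation $k^2-j^2=n$ has $O(D^\eps)$ solutions in $\Sigma$. If $|n|\le CD^4$, this is the divisor bound. If $|n|>CD^4$, then $|k|$ in the first case, and $k-j=n/(k+j)$ in the second, lies in an interval of length less than $1$. Also, there are $O(D)$ values of $j$, and $O(L_+^{1/2})$ values of $k$ for each of them. Thus, for $0<\vartheta<1$,
\[
L_-n_\Sigma\les L_-\min\{D^\eps L_+,\,DL_+^{1/2}\}\les D^{\eps+\vartheta}(L_1L_2)^{1-\vartheta/4}.
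\]
Take $\eps+\vartheta\le s$. We then sum over $I$ by the Cauchy--Schwarz inequality, since $k$ stays within $O(D)$ of $I$, and finally over $D$.

\end{document}
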